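# A sharp volume growth gap for manifolds with small quadratic curvature decay

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a complete manifold of dimension $n\ge3$ with $\limsup r^2|K|<\varepsilon(n,\delta)$. We show that $M$ consists of conical ends over spherical space forms and a remainder of volume growth $O(R^{n-1+\delta})$. No volume, convexity or topological hypothesis is made, and the threshold $n-1$ is sharp. In particular, for $n\ge 3$, Lott's finiteness theorem holds without volume pinching and with a curvature constant depending only on $n$.

## 1. Introduction

Let $(M^n,g)$ be complete, connected and noncompact, with base point $p$. Put $r=d(p,\cdot)$, $B_R=\{r<R\}$ and
$$A(M)=\limsup_{x\to\infty}\ r(x)^2\max_{P\subset T_xM}|K(P)|.$$
Call $M$ *noncollapsed* if $\liminf_{x\to\infty}r(x)^{-n}\operatorname{vol}B(x,r(x)/2)\ge c$ for some $c>0$.

### Previous results

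Lott [L, Theorem 1] proved that $M$ has finite topological type, with ends that are cones over spherical space forms, under three hypotheses:

* $M$ is noncollapsed with constant $c$;
* $R^{-n}\operatorname{vol}B_R$ is asymptotically within $\varepsilon$ of a constant $c'>0$;
* $A(M)\le\varepsilon$.

Here $\varepsilon=\varepsilon(n,c,c')$. He showed that the volume pinching cannot be dropped when $n=2$. For $n\ge3$ he could replace it by a large-scale convexity assumption, with $\varepsilon=\varepsilon(n,c)$.

Tian and Viaclovsky [TV1, TV2] assumed $A(M)=0$ and a Euclidean lower volume bound for all balls. They obtained finitely many ends, all asymptotically locally Euclidean of order zero, and $\operatorname{vol}B_R=O(R^n)$. They also needed a finiteness condition, such as $b_1(M)<\infty$, or a Sobolev inequality together with $\mathrm{Ric}_-\in L^{n/2}$.

Other structure theorems assume faster curvature decay [A, BKN, CL], cone structure at infinity [PT, LS], poles in all asymptotic cones [Y], or Ricci-flatness in dimension four [LZ].

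### New results

We assume only that $A(M)$ is small. Let $\Gamma\subset O(n)$ be finite and act freely on $S^{n-1}$. A *$\delta$-conical end with group $\Gamma$* is an unbounded component $E$ of some set $\{r>s\}$ with the following two properties.

* $E$ is diffeomorphic to $(S^{n-1}/\Gamma)\times\mathbb R$.
* For each $t>s$, the set $E\cap\{t\le r\le2t\}$ is $(1+\delta)$-bi-Lipschitz to the corresponding annulus in a cone $dr^2+r^2g_t$, by a map preserving $r$. Here $g_t$ is a metric on $S^{n-1}/\Gamma$ with curvature in $[1-\delta,1+\delta]$.

Bi-Lipschitz statements refer to path metrics. Let $v_n$ be the volume of the Euclidean unit ball.

**Theorem 1.** *For $n\ge3$ and $0<\delta\le1/3$ there is $\varepsilon(n,\delta)>0$ with the following property. If $A(M)<\varepsilon(n,\delta)$, then $M$ has an at most countable, possibly empty, family of disjoint $\delta$-conical ends $E_i$, with groups $\Gamma_i$, such that the following hold for $M_0=M\setminus\bigcup E_i$.*

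*(a) $\Theta:=\sum_i1/|\Gamma_i|<\infty$.*

*(b) $\operatorname{vol}(M_0\cap B_R)=O(R^{n-1+\delta})$.*

*(c) The lower and upper limits of $\operatorname{vol}B_R/(v_nR^n)$ lie in $[(1-\delta)\Theta,(1+\delta)\Theta]$.*

*(d) Either $M_0$ contains balls $B(x_j,r(x_j)/2)$ with $x_j\to\infty$, or $M_0$ is compact. In the second case the family is finite, and $M$ is diffeomorphic to the interior of a compact manifold with boundary $\bigsqcup_iS^{n-1}/\Gamma_i$.*

**Corollary 2.** *For $n\ge3$ there is $\varepsilon_n>0$ such that $A(M)<\varepsilon_n$ implies $\operatorname{vol}B_R=O(R^n)$. Suppose in addition that either*

*(i) $M$ is noncollapsed, with any constant $c>0$; or*

*(ii) $M$ has one end and $\limsup R^{-n}\operatorname{vol}B_R>0$.*

*Then $M$ is diffeomorphic to the interior of a compact manifold whose boundary components are spherical space forms. The exponent $n$ in (i) and (ii) can be replaced by any $\alpha>n-1$, if $\varepsilon_n$ is allowed to depend on $\alpha$.*

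For $n\ge3$, case (i) removes Lott's volume pinching, his convexity assumption, and the dependence of $\varepsilon$ on $c$ and $c'$. The upper volume bound needs none of the auxiliary hypotheses of [TV1, TV2].

**Corollary 3.** *Let $n\ge3$ and $A(M)=0$.*

*(i) The limit of $\operatorname{vol}B_R/(v_nR^n)$ exists and equals $\sum_i1/|\Gamma_i|$.*

*(ii) Let $(G,o)$ be a pointed Gromov–Hausdorff limit of $(M,t_j^{-2}g,p)$ with $t_j\to\infty$. If $G\setminus\{o\}$ is connected and $n$-dimensional, then $G$ is a flat cone $\mathbb R^n/\Gamma$ with vertex $o$.*

Petrunin and Tuschmann [PT, Question 1] asked whether $G$ must be a cone whenever $G\setminus\{o\}$ is connected and $\dim G\ge3$. Part (ii) answers this for top-dimensional limits, and hence completely for three-manifolds.

### Sharpness

On $\mathbb R^{n-1}\times S^1$, take a metric equal to $dt^2+t^2g_{S^{n-2}}+t^{2a}d\theta^2$ for large $t$, where $0<a<1$. Its curvature operator is diagonal, with nonzero eigenvalues $a(1-a)t^{-2}$ and $-at^{-2}$. So $A(M)=a$, the volume grows like $R^{n-1+a}$, and there is no conical end. Thus (b) fails with $\delta=0$, however small $\varepsilon$ is.

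Lott's surfaces of infinite type [L, Theorem 2] show that $n\ge3$ is needed. Their products with flat tori show that $M_0$ can have infinite topology.

For odd $n$ we have $|\Gamma_i|\le2$, so the family in Theorem 1 is finite. For even $n$ we do not claim this in general. The constant $\varepsilon(n,\delta)$ is not explicit.

### Method

Call a point bad if $r$ does not look like a Euclidean distance function in exponential coordinates there. We first show that the bad region has finite measure for $r^{-n}d\mathrm{vol}$. The use of $\Delta r$ and the closing up of almost Euclidean annuli have precedents in [BKN, PT, TV1]. Here they must work under collapse, and the errors must not accumulate along long necks.

It follows that distant bad points are collapsed. Using local symmetries, as in Fukaya's theory [F], we show that many geodesics from such a point pass close to $p$. A Santaló-type count with Liouville measure then gives the sharp exponent.

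## 2. Notation

Put $m=n-1$. Unless stated otherwise, the positive constants $c,C$, and those in $O(\eta)$ and $O(\sqrt\eta)$, depend only on $n$. We always take $\varepsilon\le e^{-30}$.

Call $(M,p)$ *$\varepsilon$-flat* if on $\{r\ge\varepsilon\}$ we have
$$|K|\le\varepsilon r^{-2},\qquad \operatorname{Hess}(r^2/2)\le(1+2\varepsilon)g,\qquad \Delta r\le m(1+2\varepsilon)/r,$$
the last two in the barrier sense. This property is preserved by scaling distances down.

If $A(M)<\varepsilon$, then a rescaling of $M$ is $\varepsilon$-flat. Indeed, suppose $|K|\le\varepsilon r^{-2}$ on $\{r\ge r_0\}$, and let $\gamma$ be minimizing from $p$ to $x$. Then $r_0+d(\gamma(r_0),\cdot)$ is an upper barrier for $r$ at $x$. The index form, applied to linear multiples of parallel fields, bounds its Hessian on $\gamma'^\perp$ by $(1+\varepsilon)/(r(x)-r_0)$. This is at most $(1+2\varepsilon)/r(x)$ when $r(x)$ is large.

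On $M\setminus\{p\}$ put
$$\tau=\log r,\qquad \hat g=r^{-2}g,\qquad d\nu=r^{-n}d\mathrm{vol}.$$
Write $\hat d$ for the distance of $\hat g$, and $\hat B$ for closed $\hat d$-balls and neighbourhoods. The function $\tau$ is $1$-Lipschitz for $\hat d$, and its level sets have measure zero. Also $B(x,r(x)/2)\subset\hat B(x,1)$.

Bishop–Gromov comparison on small balls, followed by chaining, gives
$$\nu(\hat B(x,25))\le C\nu(\hat B(x,10^{-3}))\qquad\text{if }r(x)\ge1.\tag{1}$$
Hence, if $S\subset\{r\ge1\}$ is bounded and $S'$ is a maximal $3$-separated subset for $\hat d$, then
$$\nu(\hat B(S,20))\le C\sum_{z\in S'}\nu(\hat B(z,10^{-3})),\tag{2}$$
and the balls $\hat B(z,1)$, $z\in S'$, are disjoint.

The Laplacian bound also holds distributionally. So
$$\mu=2m\varepsilon\,\nu-\operatorname{div}(r^{-m}\nabla r)\,\mathrm{vol}$$
is a nonnegative Radon measure on $\{r>\varepsilon\}$. Like $\nu$, it is scale invariant. For Lipschitz $\varphi$ with compact support in this set,
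$$\int\varphi\,d\mu=2m\varepsilon\int\varphi\,d\nu+\int r\langle\nabla\varphi,\nabla r\rangle\,d\nu.\tag{3}$$

Finally, define the continuous, scale-invariant *defect*
$$D(x)=\min_{\mathbf e\in T_xM,\ |\mathbf e|=1}\ \max_{|v|\le1/10}\left|\frac{r(\exp_x(r(x)v))}{r(x)}-|v+\mathbf e|\right|.$$

## 3. Points of definite defect

### Limits in exponential coordinates

Consider $\varepsilon_i$-flat manifolds $M_i$ with $\varepsilon_i\to0$, and points $x_i$ with $r(x_i)=1$. All limits in $i$, and the phrase "almost all $i$", refer to a fixed nonprincipal ultrafilter. Identify $T_{x_i}M_i$ with $\mathbb R^n$ and put
$$\pi_i=\exp_{x_i},\qquad g_i=\pi_i^*g,\qquad\rho_i=r\circ\pi_i,\qquad h_i(w)=\min_{0\le s\le1}\rho_i(sw).$$

Fix $\sigma,L>0$. By Rauch comparison, $g_i$ is within $o(1)$ of the Euclidean metric on the star-shaped set $\{h_i>\sigma\}\cap B(0,L)$. Hence $\max(h_i,\sigma)$ is $(1+o(1))$-Lipschitz on $B(0,L)$. So $h_i$ converges locally uniformly to a $1$-Lipschitz function $h\ge0$, which is nonincreasing along rays from $0$.

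The set $U=\{h>0\}$ is open, star-shaped, and contains $B(0,1)$. Uniformly on compact subsets of $U$, the metrics $g_i$ tend to the Euclidean metric, their curvatures tend to zero, and $\rho_i$ tends to a locally $1$-Lipschitz function $\rho$.

Short minimizing $g_i$-geodesics converge to straight segments. The Hessian bound therefore implies that
$$\rho(z)^2-|z|^2\ \text{ is concave on every segment in }U.\tag{4}$$
Lifting minimizing geodesics to the base point shows that $|\nabla\rho|=1$ wherever $\rho$ is differentiable. At such points put
$$q(z)=z-\rho(z)\nabla\rho(z).$$
Let $\mathcal O\subset B(0,2)$ be the set of all $q(z)$ with $|z|<1/4$. These are the apparent positions of the base point.

**Lemma 4.** *If $q\in\mathcal O$, then $\rho\le|\cdot-q|$ on $B(0,1)$, and $h(q)=0$.*

*Proof.* Let $q=q(z)$. The tangent-line inequality for (4) reads $\rho(z')\le|z'-q|$ whenever $[z,z']\subset U$. This proves the first claim.

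Put $z_s=z-s\nabla\rho(z)$ for $0\le s<\rho(z)$, and suppose $[z,z_s]\subset U$. The preceding inequality and the Lipschitz bound give $\rho(z_{s'})=\rho(z)-s'$ for $s'\le s$. The triangle with vertices $0,z,z_s$ lies in $U$. So for $0\le t\le1$,
$$\rho(tz_s)\ge\rho(z_{ts})-(1-t)|z|=t(\rho(z)-s)+(1-t)(\rho(z)-|z|).$$
Thus $h(z_s)\ge\min(\rho(z)-s,1/2)$. By continuity of $h$, the condition $[z,z_s]\subset U$ is both open and closed in $s\in[0,\rho(z))$, so it always holds. Finally, $h(q)=\lim h(z_s)\le\lim\rho(z_s)=0$. ∎

**Lemma 5.** *Let $\pi_i':B(a,4\sigma)\to M_i$ and $\pi_i'':B(b,4\sigma)\to M_i$ be local diffeomorphisms whose pulled-back metrics tend uniformly to the Euclidean metric. Suppose $\pi_i'(a_i)=\pi_i''(b_i)$, where $a_i\to a$ and $b_i\to b$. Then for almost all $i$ there is a unique continuous $f_i$ on $B(a,\sigma)$ with $\pi_i''f_i=\pi_i'$ and $f_i(a_i)=b_i$. These maps are injective local isometries, and they converge uniformly to a Euclidean motion.*

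*Proof.* Define $f_i$ by lifting the images of segments starting at $a_i$. The length bound keeps the lifts in the chart. In the same way, define a map $f_i'$ in the opposite direction on $B(b,2\sigma)$. Both maps are $(1+o(1))$-Lipschitz, and $f_i'f_i=\mathrm{id}$ by uniqueness of lifts. So the limit preserves distances. ∎

Applying this to $\exp_{x_i'}$ and $\pi_i$, with $\sigma=1/5$, gives the implication
$$\rho=|\cdot-q|\text{ on }B(0,1/8)\ \text{ and }\ d(x_i,x_i')\le1/100\quad\Longrightarrow\quad D(x_i')\to0.\tag{5}$$

**Lemma 6.** *For each $\eta>0$ there is $\kappa(\eta)>0$, also depending on $n$, with the following property. If $M$ is $\varepsilon$-flat with $\varepsilon\le\kappa(\eta)$, and $r(x)\ge1$ and $D(x)\ge\eta$, then*
$$\mu(\hat B(x,1))\ge\kappa(\eta)\,\nu(\hat B(x,1)).$$

*Proof.* Otherwise, by rescaling and (1), we get a sequence as above with $D(x_i)\ge\eta$ and
$$\mu(B(x_i,1/8))/\operatorname{vol}B(x_i,1/8)\to0.$$
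Let $d_i$ be the largest multiplicity of $\pi_i$ on $B(0,1/8)$. Any two points of $B(x_i,1/8)$ are joined by a path of length less than $1/4$. Lifting such paths shows that every point of this ball has at least $d_i$ preimages in $B(0,1/2)$. Hence $d_i\operatorname{vol}B(x_i,1/8)\le C$, and so $(\pi_i^*\mu)(B(0,1/8))\to0$.

Since $d\rho_i\to d\rho$ weakly and the $g_i$ converge uniformly, $\operatorname{div}(\rho^{-m}\nabla\rho)=0$ on $B(0,1/8)$. As $|\nabla\rho|=1$ almost everywhere, this gives $\Delta(\rho^2/2)=n$. So the concave function (4) is harmonic, and therefore affine. Its gradient is $-2q(z)$. Thus $q(z)$ is a constant $q$, and $\rho=|\cdot-q|$ on $B(0,1/8)$. By (5), $D(x_i)\to0$, a contradiction. ∎

### Collapsed points

Let $\mathfrak g$ be the vector space of Euclidean Killing fields $\xi$ with $\xi\rho=0$ almost everywhere on $U$. Their local flows in $U$ preserve $\rho$.

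**Lemma 7.** *If $\operatorname{inj}(x_i)\to0$, then for every $w\in U$ there is $\xi\in\mathfrak g$ with $\xi(w)\ne0$.*

*Proof.* Say that a Euclidean motion $\alpha$ is *realized at* $a\in U\cap\alpha^{-1}U$ if, on some ball about $a$, it is the uniform limit of continuous maps $f_i$ with $\pi_if_i=\pi_i$. Then $\rho\circ\alpha=\rho$ near $a$. Realizations can be composed, and by Lemma 5 they can be inverted.

By Lemma 5, a realization at $a$ extends to a ball whose radius depends only on the distances of $a$ and $\alpha a$ from $\partial U$. Consequently:

$(*)$ The set of points at which $\alpha$ is realized is open and closed in $U\cap\alpha^{-1}U$.

*Step 1. At each $w\in U$, one of the following holds.*

(I) There are motions $\alpha_k\to\mathrm{id}$, realized at $w$, with $\alpha_kw\ne w$.

(II) For some $\sigma>0$ and almost all $i$, the only point of $\pi_i^{-1}(\pi_iw)$ in $B(w,\sigma)$ is $w$.

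Let $P$ be the set of limits in $U$ of sequences $b_i\in\pi_i^{-1}(\pi_iw)$. By Lemma 5, each point of $P$ has the form $\beta w$ with $\beta$ realized at $w$.

Suppose $w$ is not isolated in $P$. Choose distinct points $\beta_kw\to w$, and pass to a subsequence along which $\beta_k$ converges. By $(*)$, $\beta_k^{-1}$ is realized at $\beta_{k+1}w$ for large $k$. The motions $\beta_k^{-1}\beta_{k+1}$ then give (I).

Suppose instead that $w$ is isolated in $P$. For small $\sigma$, the finite sets $P_i=\pi_i^{-1}(\pi_iw)\cap\overline B(w,\sigma)$ have diameter tending to zero. Given $b_i\in P_i$, the map $f_i$ of Lemma 5 taking $w$ to $b_i$ permutes $P_i$.

Near $w$, the metrics $g_i$ have bounded curvature and a uniform lower volume bound, hence a uniform lower injectivity radius bound [CGT]. So $P_i$ has a unique Riemannian centre of mass [K], which $f_i$ fixes. Uniqueness of lifts gives $f_i=\mathrm{id}$, so $b_i=w$. This is (II).

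*Step 2. Alternative (I) holds everywhere.* Since $\operatorname{inj}(x_i)\to0$, there are geodesic loops at $x_i$ with length tending to zero. So (II) fails at $0$, and there are nontrivial motions $\alpha_k\to\mathrm{id}$ realized at $0$. By $(*)$, applied along $[0,w]$, they are realized at $w$ for large $k$. If (II) held at $w$, the realizing maps would fix $w$ and so be the identity. This is impossible, because $\alpha_k\neq\mathrm{id}$.

*Step 3. Passage to Killing fields.* We follow the proof of Cartan's closed subgroup theorem. Take $\alpha_k$ as in (I) at $w$. By $(*)$, on any given compact subset of $U$ we have $\rho\circ\alpha_k=\rho$ for large $k$.

Choose a linear complement $\mathfrak h$ of $\mathfrak g$ in the space of Killing fields. Write $\alpha_k=\exp(\xi_k)\exp(\zeta_k)$, with $\xi_k\in\mathfrak g$ and $\zeta_k\in\mathfrak h$ tending to zero. Then $\exp(\zeta_k)$ also preserves $\rho$ on any given compact subset of $U$ for large $k$.

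Suppose that infinitely many $\zeta_k$ are nonzero, and let $\zeta\in\mathfrak h$ be a subsequential limit of $\zeta_k/|\zeta_k|$. Iterating $\exp(\zeta_k)$ a total of $\lfloor s/|\zeta_k|\rfloor$ times shows that the local flow $\exp(s\zeta)$ preserves $\rho$. Then $0\ne\zeta\in\mathfrak g\cap\mathfrak h$, a contradiction.

So $\alpha_k=\exp(\xi_k)$ for large $k$, and $\xi_k(w)\ne0$. ∎

The next proposition is the source of the exponent $n-1$. A Euclidean ball of radius $\lambda$ at distance $1$ has visual measure about $\lambda^m$. From a collapsed point of definite defect, the ball about $p$ looks larger by a factor of almost $\lambda^{-1}$.

**Proposition 8.** *Given $n$, $\eta>0$, $\delta>0$ and $j_0\in\mathbb N$, there is an integer $J\ge j_0$ with the following property. Let $M$ be $\varepsilon$-flat with $\varepsilon\le1/J$. Suppose that $r(x)\ge1$, that $\operatorname{inj}(x)\le r(x)/J$, and that $D(x')\ge\eta$ for some $x'$ with $d(x,x')\le r(x)/100$. Then for some integer $j\in[j_0,J]$ the set*
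$$V_j(x)=\Big\{v\in T_xM:\ |v|=1,\ \min_{0\le s\le2r(x)}r(\exp_xsv)\le e^{-j}r(x)\Big\}$$
*has spherical measure at least $e^{-j(m-1+\delta/2)}$.*

*Proof.* Otherwise take counterexamples with $J\to\infty$, rescale so that $r(x_i)=1$, and form the limit above. We claim that $\{h=0\}\cap B(0,2)$ contains a curve whose radial projection to $S^m$ is nonconstant.

*Case 1: some $\xi\in\mathfrak g$ is nonzero at some $q=q(z)\in\mathcal O$.* Put $\alpha_s=\exp(s\xi)$. For small $s$ we have $\alpha_sq=q(\alpha_sz)\in\mathcal O$. By Lemma 4, this curve lies in $\{h=0\}$, and $|z-\alpha_sq|$ is minimal at $s=0$. Hence $\xi(q)\perp q-z$. On the other hand,
$$\langle q,q-z\rangle\ge\rho(z)(\rho(z)-|z|)>0.$$
So $\xi(q)$ is not parallel to $q$, and the claim follows.

*Case 2: every $\xi\in\mathfrak g$ vanishes on $\mathcal O$.* By (5), $\mathcal O$ contains distinct points $q_1,q_2$. Killing fields are affine, so all of $\mathfrak g$ vanishes on $[q_1,q_2]$. By Lemma 7, this segment lies in $\{h=0\}$.

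Its endpoints have different directions. For suppose $q_2=q(z)=tq_1$ with $t>1$. Since $|q_1|\ge1>|z|$, we would have $|z-q_1|<|z-q_2|=\rho(z)$, contrary to Lemma 4. This proves the claim.

For small $\lambda$, the $\lambda/4$-neighbourhood of the projected curve in $S^m$ has measure at least $c_*\lambda^{m-1}$, where $c_*>0$ depends on the curve. For $v$ in this neighbourhood, $h(2v)\le\lambda/2$, because $h$ is $1$-Lipschitz and radially nonincreasing.

Fix $\lambda=e^{-j}$, with $j\ge j_0$ so large that this applies and $e^{-j\delta/2}\le c_*$. For almost all $i$, we have $j\le J$ and the whole neighbourhood lies in $V_j(x_i)$. This is a contradiction. ∎

## 4. Regions of small defect

The next lemma is where $n\ge3$ is essential.

**Lemma 9.** *Let $\eta$ be sufficiently small in terms of $n$, and let $M$ be $\varepsilon$-flat with $\varepsilon\le\eta$. Suppose $30\le k\le\tau(x)\le k+1$ and $D<\eta$ on $\hat B(x,10)$. Let $W$ be the component of $\{k-1\le\tau\le k+2\}$ containing $x$.*

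*Then $W\subset\hat B(x,7)$, and there is a $(1+C\sqrt\eta)$-bi-Lipschitz homeomorphism*
$$(W,\hat g)\to\Sigma\times[k-1,k+2]$$
*whose second component is $\tau$. Here $\Sigma$ is diffeomorphic to a spherical space form $S^m/\Gamma$, has curvature $1+O(\eta)$, and has volume $(1+O(\eta))\operatorname{vol}(S^m)/|\Gamma|$.*

*Proof.* Rescale so that $r(x)=1$. This translates $[k-1,k+2]$ to an interval $I\subset[-2,2]$. We work in the interior of $\hat B(x,10)$, where $e^{-10}\le r\le e^{10}$.

Let $\mathbf e_y$ attain the minimum defining $D(y)$. Let $v$ be the initial unit vector of a minimizing geodesic from $y$ to $p$. Then $|v/10+\mathbf e_y|\le9/10+\eta$, and squaring gives
$$|v+\mathbf e_y|\le C\sqrt\eta.\tag{6}$$

*Smoothing.* Fix a nonzero smooth radial bump function $\phi(|v|^2)\ge0$, supported in $|v|\le e^{-10}/10$. Let $dV_y$ be the volume element of $\exp_y^*g$, and put
$$F(y)=\frac{\int\frac12r(\exp_yv)^2\,\phi(|v|^2)\,dV_y(v)}{\int\phi(|v|^2)\,dV_y(v)}-c_0,$$
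where $c_0$ is the Euclidean $\phi$-average of $|v|^2/2$.

To differentiate $F$ at $y$, lift to the chart $\exp_y$, and let $\tilde d$ be the distance of the pulled-back metric. For $a$ near $0$, the value $F(\exp_ya)$ is given by the same two integrals, with the fixed measure $dV_y$ and the kernel $\phi(\tilde d(a,v)^2)$. So $F$ is smooth, and only the kernel is differentiated.

At $a=0$, the function $\tilde d(a,v)^2$ has value $|v|^2$, gradient $-2v$, and Hessian $2g+O(\eta)$ by Hessian comparison. Moreover,
$$dV_y=(1+O(\eta))\,dv,\qquad r(\exp_yv)=|v+r(y)\mathbf e_y|+O(\eta).$$
Thus the $2$-jet of $F$ differs by $O(\eta)$ from the result of the Euclidean computation, which is the $2$-jet of $|a+r(y)\mathbf e_y|^2/2$. For $b=\sqrt{2F}$ we get
$$b=r+O(\eta),\qquad\nabla b=\mathbf e_y+O(\eta),\qquad\operatorname{Hess}b=\frac{g-db^2}{b}+O(\eta).\tag{7}$$

*A closed level set.* Let $\Sigma$ be the component of $\{b=b(x)\}$ through $x$. By the Gauss equation, its curvature is $1+O(\eta)$. Curves in $\Sigma$ of length at most $4$ starting at $x$ stay in $\hat B(x,5)$. So the closed intrinsic ball of radius $4$ about $x$ is compact.

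Since $m\ge2$, the Bonnet–Myers argument excludes minimizing geodesics in $\Sigma$ of length greater than $3.5$. Hence $\Sigma$ is compact, with diameter at most $3.5$.

A closed manifold with curvature sufficiently close to $1$ is diffeomorphic to a spherical space form [GKR]. By Klingenberg's estimate [CE], the universal cover of $\Sigma$ has injectivity radius at least $\pi-O(\eta)$. Volume comparison from both sides shows that this cover has volume $(1+O(\eta))\operatorname{vol}S^m$.

*The product structure.* Flow $\Sigma$ along $Y=b\nabla b/|\nabla b|^2$. The function $\log b$ increases at unit rate, and the $\hat g$-speed is $1+O(\eta)$. We obtain an embedding $\Phi:\Sigma\times[-3,3]\to\hat B(x,7)$.

By (7), $\mathcal L_Yg=(2+O(\eta))g$ on vectors tangent to the level sets of $b$. Therefore
$$\Phi^*\hat g=(1+O(\eta))(g_\Sigma+ds^2).$$
By (6) and (7), the function $\tau\circ\Phi-s$ has size $O(\eta)$ and Lipschitz constant $O(\sqrt\eta)$. So we may replace the coordinate $s$ by $\tau$, with bi-Lipschitz constant $1+C\sqrt\eta$.

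The part of the image of $\Phi$ where $\tau\in I$ is compact and connected, and it lies in the open set $\Phi(\Sigma\times(-3,3))$. It is therefore the whole component $W$. ∎

## 5. The bad region has finite measure

Fix $0<\delta\le1/3$, and let $\eta$ be sufficiently small in terms of $n$ and $\delta$. Let $M$ be $\varepsilon$-flat with $\varepsilon\le\eta$. For integers $k$, put
$$L_k=\{k\le\tau\le k+1\},\qquad Z=\{r\ge1,\ D\ge\eta\}.$$
A *cell of level $k$* is a component of $L_k$. A *block* is a cell $Q$ of level at least $30$ with $\hat d(Q,Z)>10$.

Lemma 9 applies at every point of a block $Q$. It shows that $Q$ is the middle third of a product region $W=Q^-\cup Q\cup Q^+$, whose other two thirds are cells. We call these the predecessor and the successor of $Q$. Both $Q\mapsto Q^-$ and $Q\mapsto Q^+$ are injective. Distinct blocks of one level are at $\hat d$-distance at least $1$, so each level has finitely many.

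The blocks fall into maximal *chains* of successive blocks, which may be finite or infinite. The number $w=\operatorname{vol}(S^m)/|\pi_1(Q)|$ is constant along a chain, and we call it the *weight* of the chain. For small $\eta$, Lemma 9 gives
$$(1-\delta)w|I|\le\nu(W\cap\tau^{-1}I)\le(1+\delta)w|I|\tag{8}$$
for every interval $I\subset\tau(W)$. In particular, the weight of a chain and the measures of its blocks, their predecessors and their successors all agree within a factor $2$.

Let $N$ be the set of points of $\{\tau\ge30\}$ that lie in no block. A cell of level at least $30$ which is not a block lies in $N$, up to a null set. Moreover,
$$\hat B(Z,10)\cap\{\tau\ge30\}\subset N\subset\hat B(Z,20).\tag{9}$$
For the second inclusion, suppose $\tau(x)\ge30$ and $\hat d(x,Z)>20$. By Lemma 9, any cell of level at least $30$ containing $x$ lies in $\hat B(x,7)$, so it is a block.

**Proposition 10.** *If $\varepsilon$ is sufficiently small in terms of $n$ and $\eta$, then $\nu(N)<\infty$.*

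*Proof.* We apply (3) to a test function that vanishes on the middle of each long chain. This keeps the error term $2m\varepsilon\int\varphi\,d\nu$ from accumulating there.

Let $\eta_1<\eta$ be a constant to be chosen, and assume $\varepsilon\le\min(\eta_1,\kappa(\eta),\kappa(\eta_1))$. Put $Z_1=\{r\ge1,\ D\ge\eta_1\}$. Call a block $Q$ *fine* if $\hat d(Q,Z_1)>10$. By Lemma 9, a fine block satisfies
$$|\nu(Q)-w|\le C\sqrt{\eta_1}\,w.\tag{10}$$

Fix an integer $T>30$, and truncate all chains to the levels $30,\dots,T-1$. Put
$$a_0=\nu\{0\le\tau\le30\},\qquad a_T=\nu\{T\le\tau\le T+30\},\qquad u=\nu(N\cap\{\tau\le T\}).$$
The predecessor of the first block of a chain is not a block, and these predecessors are distinct. Summing over the truncated chains therefore gives
$$\sum w\le2(a_0+u).\tag{11}$$

*The test function.* Consider a truncated chain with at least two fine blocks. Let $Q'$ and $Q''$ be its first and last fine blocks, with levels $k'$ and $k''$. Set $\psi=k'+1-\tau$ on $Q'$, $\psi=\tau-k''$ on $Q''$, and $\psi=0$ on the blocks between them. Do this for every such chain, and set $\psi=1$ everywhere else. Then $\psi$ is Lipschitz, and it is locally constant outside the fine blocks.

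Let $\chi$ be $0$ outside $[0,T+30]$, $1$ on $[30,T]$, and linear on the two remaining intervals. Put $\varphi=\psi\,\chi(\tau)$. Let $u'$ be the total measure of the non-fine blocks of level less than $T$ on which $\psi=1$.

*Upper bounds.* Each truncated chain has at most two fine blocks on which $\psi\not\equiv0$. So (11) gives
$$\int\varphi\,d\nu\le9(a_0+u)+u'+a_T.$$
The blocks $Q'$ and $Q''$ of one chain have the same weight. So (10) and (11) give
$$\int r\langle\nabla\varphi,\nabla r\rangle\,d\nu=\frac{a_0-a_T}{30}+\sum\big(\nu(Q'')-\nu(Q')\big)\le\frac{a_0-a_T}{30}+C\sqrt{\eta_1}\,(a_0+u).$$

*Lower bounds.* Every point of $N\cap\{\tau\le T\}$ is within $\hat d$-distance $20$ of some $z\in Z$. The ball $\hat B(z,1)$ meets no block and lies in $\{9\le\tau\le T+21\}$. So $\varphi\ge3/10$ on it. By (2) and Lemma 6,
$$\int\varphi\,d\mu\ge c\,\kappa(\eta)\,u.$$

Now let $Q$ be a block counted in $u'$. Some $z\in Z_1$ has $\hat d(z,Q)\le10$, and then $Q\subset\hat B(z,20)$. The connected set $\hat B(z,10)$ meets $Q$ and meets no fine block, so $\psi=1$ on it. Again $\varphi\ge3/10$ on $\hat B(z,1)$, and so
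$$\int\varphi\,d\mu\ge c\,\kappa(\eta_1)\,u'.$$

*Conclusion.* Inserting these bounds in (3) yields
$$c\kappa(\eta)u+c\kappa(\eta_1)u'+\frac{a_T}{30}\le\frac{a_0}{30}+C\sqrt{\eta_1}\,(a_0+u)+C\varepsilon\,(a_0+u+u'+a_T).$$
First choose $\eta_1$ so that $C\sqrt{\eta_1}\le c\kappa(\eta)/4$. Then choose $\varepsilon$ so that
$$C\varepsilon\le\min\big(c\kappa(\eta)/4,\ c\kappa(\eta_1),\ 1/30\big).$$
We obtain a bound for $u$ that is independent of $T$. ∎

## 6. The sharp rate of decay

Put $N_k=\nu(N\cap L_k)$ and $\beta=1-\delta$.

**Proposition 11.** *If $\varepsilon$ is sufficiently small in terms of $n,\eta,\delta$, then $\sup_ke^{\beta k}N_k<\infty$.*

*Proof.* Let $j_0\ge2$ be a constant, depending only on $n$ and $\delta$, to be chosen below. Take $J$ from Proposition 8. Assume that $\varepsilon\le1/J$ and that Proposition 10 applies. Put
$$Z'=\{x:\ r(x)\ge1,\ d(x,Z)\le r(x)/100\},\qquad b_k=\nu(Z'\cap L_k).$$
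The set $Z'$ contains $\hat B(z,10^{-3})$ whenever $z\in Z$ and $\tau(z)\ge1$. So (2) and (9) give
$$N_k\le C\sum_{|k'-k|\le21}b_{k'}.\tag{12}$$

For distant $x\in Z'$, the ball $\hat B(x,1)$ lies in $N$. By Proposition 10, its $\nu$-measure tends to zero as $x\to\infty$ in $Z'$. By the curvature bound, $\operatorname{inj}(x)/r(x)$ also tends to zero. Thus Proposition 8 applies at every $x\in Z'\cap L_k$ once $k$ is large.

Fix such a $k$, with $k\ge J+30$. Let $\Lambda$ be Liouville measure on the unit tangent bundle, and let $V_j$ be the compact set $\bigcup_{x\in Z'\cap L_k}V_j(x)$. Integrating Proposition 8 over $x$ gives
$$e^{nk}b_k\le\operatorname{vol}(Z'\cap L_k)\le\sum_{j=j_0}^Je^{j(m-1+\delta/2)}\Lambda(V_j).\tag{13}$$

*Counting geodesics.* Fix $j$ and put $l=k+1-j$. Let $H$ be obtained from $L_l$ by removing the blocks whose chains contain a block of level $k+2$. Each remaining block of level $l$ belongs to a finite chain. The successor of the last block of that chain is a non-block cell of level at most $k+2$, and different chains give different cells. Hence
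$$\nu(H)\le2\sum_{i=l}^{k+2}N_i.\tag{14}$$

Consider a geodesic with initial vector in $V_j$. It starts in $\{\tau\ge l+1\}$ and reaches $\{\tau=l\}$ within time $2e^{k+1}$. Until it first does so, it stays in $\{l\le\tau\le k+3\}$. The last portion of this arc crosses a single cell $Q$ of level $l$, which takes time at least $e^{l+1}-e^l\ge e^l$.

We claim that $Q\subset H$. Otherwise the blocks of levels $l,\dots,k+2$ in the chain of $Q$ form a component of $\{l\le\tau\le k+3\}$. This component would contain the starting point of the geodesic. But that point lies in $Z'$, and so lies in no block.

Thus each of these geodesics spends time at least $e^l$ in $H$ during $[0,2e^{k+1}]$. The geodesic flow preserves $\Lambda$, so Fubini's theorem gives
$$e^l\Lambda(V_j)\le2e^{k+1}\operatorname{vol}(S^m)\operatorname{vol}(H)\le Ce^{k+nl}\nu(H).$$
That is, $\Lambda(V_j)\le Ce^{nk-mj}\nu(H)$. Combining this with (12), (13) and (14), we find $k_1$ such that
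$$N_k\le C\sum_{j=j_0}^Je^{-j(1-\delta/2)}\sum_{i=k-j-20}^{k+23}N_i\qquad(k\ge k_1).\tag{15}$$
Here $k_1$ may depend on $M$, but $C$ depends only on $n$.

*Solving the recursion.* Choose $j_0$ so that
$$Ce^{20}\sum_{j\ge j_0}(j+44)e^{-j\delta/2}\le\tfrac12.$$
For $t>0$ put $\theta_k=\min(e^{\beta k},t)$ and $S_t=\sup_k\theta_kN_k$. This supremum is finite by Proposition 10.

If $i\ge k-j-20$, then $\theta_k\le e^{\beta(j+20)}\theta_i$. So (15) gives $\theta_kN_k\le S_t/2$ for $k\ge k_1$. It follows that
$$S_t\le\max_{k<k_1}e^{\beta k}N_k.$$
Now let $t\to\infty$. ∎

## 7. Proofs of the main results

**Proof of Theorem 1.** Fix $\eta=\eta(n,\delta)$ so small that (8) holds and that the bi-Lipschitz and curvature errors in Lemma 9 are at most $\delta$. Choose $\varepsilon$ as in Propositions 10 and 11, and rescale $M$ to be $\varepsilon$-flat.

*The ends.* For each infinite chain, with first level $k_i$, let $E_i$ be the union of its blocks intersected with $\{\tau>k_i\}$. By Lemma 9, $E_i$ is a component of $\{\tau>k_i\}$. These sets are disjoint. Since $g=e^{2\tau}\hat g$, their annuli have the required bi-Lipschitz description.

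For the smooth structure, patch the fields $Y$ from the proof of Lemma 9 along the chain, using a partition of unity. By (6) and (7), the resulting smooth field $X$ satisfies $|X+rv|\le C\sqrt\eta\,r$ for every minimizing unit direction $v$ towards $p$. So $\tau$, and each local function $\log b$, increases along $X$ at rate $1+O(\sqrt\eta)$.

Each hypersurface $\Sigma$ of Lemma 9 along the chain is therefore transverse to $X$, and meets each orbit through $E_i$ exactly once. Hence these hypersurfaces are mutually diffeomorphic. The flow identifies $E_i$ with a set $\{(y,s)\in\Sigma\times\mathbb R:s>s_0(y)\}$, where $s_0$ is continuous. This set is diffeomorphic to $\Sigma\times\mathbb R$. So $E_i$ is a $\delta$-conical end, and its chain has weight $w_i=nv_n/|\Gamma_i|$.

*(a)* Letting $T\to\infty$ in (11) gives $\sum w_i\le2(a_0+\nu(N))<\infty$.

*(b)* For $k\ge30$, the set $M_0\cap L_k$ consists, up to a null set, of $N\cap L_k$ and blocks of finite chains. Compare each such block with the successor of the last block of its chain. By Proposition 11,
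$$\nu(M_0\cap L_k)\le2\sum_{i\ge k}N_i\le C_Me^{-(1-\delta)k},$$
where $C_M$ is independent of $k$. Multiply by $e^{n(k+1)}$ and sum over $k\le\log R$.

*(c)* By (8),
$$\operatorname{vol}(E_i\cap B_R)\in[1-\delta,1+\delta]\cdot\frac{v_n}{|\Gamma_i|}\,(R^n-e^{nk_i})_+.\tag{16}$$
Sum over $i$, divide by $v_nR^n$, and use (a) and (b).

*(d)* For $z\in Z$, the ball $B(z,r(z)/2)$ meets no block, so it lies in $M_0$. This gives the first alternative if $Z$ is unbounded.

If $Z$ is bounded, then every cell of sufficiently high level is a block. So $M_0$ is compact, and there are finitely many chains. Cutting each $E_i$ along one of the hypersurfaces $\Sigma$ leaves a compact manifold with boundary. The flow of $X$ identifies the removed parts with open collars. ∎

**Proof of Corollary 2.** Given $\alpha>n-1$, choose $\delta\le1/3$ with $n-1+\delta<\alpha$, and use $\varepsilon(n,\delta)$. For $\alpha=n$ this gives $\varepsilon_n$. The upper volume bound follows from (a) and (c).

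In case (i), the first alternative of (d) contradicts (b).

In case (ii), (b) shows that there is a conical end. Since $M$ has only one end, the complement of this conical end is compact. Now apply (d). ∎

**Proof of Corollary 3.** (i) Theorem 1 applies for every $\delta$. By (16) and (b), each end in the family for one value of $\delta$ meets an end in the family for any other value. Two conical ends that meet are nested, and so agree outside a compact set. Hence $\Theta$ is independent of $\delta$. Let $\delta\to0$ in (c).

(ii) Under a lower curvature bound, volume-collapsed limits have dimension at most $n-1$ [BGP]. So, after passing to a subsequence, there are points $y_j$ converging to a point of $G\setminus\{o\}$ for which $r(y_j)^{-n}\operatorname{vol}B(y_j,r(y_j)/2)$ is bounded away from zero. By (a), (b) and (16), a further subsequence lies in one fixed conical end $E$.

The limits of points of $E$ form an open and closed subset of $G\setminus\{o\}$, because $\partial E$ converges to $o$. They therefore fill $G\setminus\{o\}$.

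By (1) and (8), $\nu(\hat B(x,10^{-3}))$ is bounded below on $E$. By [CGT], so is $\operatorname{inj}/r$. Since $A(M)=0$, Proposition 10 applies for every small $\eta$, after rescaling. Together with (9), it shows that $E\cap\{D\ge\eta\}$ is bounded. Thus $D\to0$ at infinity in $E$.

It follows that $G\setminus\{o\}$ is a flat manifold on which $\rho=d(o,\cdot)$ has the form $|z-q|$ in local Euclidean coordinates. So $\rho$ is smooth, $|\nabla\rho|=1$, and $\operatorname{Hess}(\rho^2/2)$ is the metric. The flow of $\nabla\rho$ identifies $G\setminus\{o\}$ with a cone $d\rho^2+\rho^2g_\Sigma$ over the compact connected manifold $\Sigma=\{\rho=1\}$. Flatness forces $\Sigma$ to have curvature $1$. Since $G$ is a length space, $G=\mathbb R^n/\Gamma$. ∎

## References

[A] U. Abresch, *Lower curvature bounds, Toponogov's theorem, and bounded topology*, Ann. Sci. École Norm. Sup. 18 (1985).

[BKN] S. Bando, A. Kasue, H. Nakajima, *On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth*, Invent. Math. 97 (1989).

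[BGP] Yu. Burago, M. Gromov, G. Perelman, *A. D. Alexandrov spaces with curvature bounded below*, Russian Math. Surveys 47 (1992).

[CE] J. Cheeger, D. Ebin, *Comparison Theorems in Riemannian Geometry*, North-Holland, 1975.

[CGT] J. Cheeger, M. Gromov, M. Taylor, *Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds*, J. Differential Geom. 17 (1982).

[CL] X. Chen, Y. Li, *On the geometry of asymptotically flat manifolds*, Geom. Topol. 25 (2021).

[F] K. Fukaya, *A boundary of the set of the Riemannian manifolds with bounded curvatures and diameters*, J. Differential Geom. 28 (1988).

[GKR] K. Grove, H. Karcher, E. Ruh, *Jacobi fields and Finsler metrics on compact Lie groups with an application to differentiable pinching problems*, Math. Ann. 211 (1974).

[K] H. Karcher, *Riemannian center of mass and mollifier smoothing*, Comm. Pure Appl. Math. 30 (1977).

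[L] J. Lott, *Manifolds with quadratic curvature decay and fast volume growth*, Math. Ann. 325 (2003); arXiv:math/0103073.

[LS] M. Li, S. Sun, *On conical asymptotically flat manifolds*, J. Math. Study 58 (2025).

[LZ] M. Li, R. Zhang, *On the structure and asymptotic geometry of gravitational instantons, I*, arXiv:2612.10407.

[PT] A. Petrunin, W. Tuschmann, *Asymptotical flatness and cone structure at infinity*, Math. Ann. 321 (2001); arXiv:1607.06257.

[TV1] G. Tian, J. Viaclovsky, *Bach-flat asymptotically locally Euclidean metrics*, Invent. Math. 160 (2005).

[TV2] G. Tian, J. Viaclovsky, *Volume growth, curvature decay, and critical metrics*, Comment. Math. Helv. 83 (2008).

[Y] N. Yeganefar, *On manifolds with quadratic curvature decay*, Compos. Math. 145 (2009).
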